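\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\renewcommand\Pr{{\mathbb P}}
\newcommand\cS{{\mathcal S}}
\newcommand\cB{{\mathcal B}}
\newcommand\cT{{\mathcal T}}
\newcommand\eps{\varepsilon}

\begin{document}
\title{A uniform Harris--Kesten Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider any translation-invariant bond percolation measure on $\Z^2$ in which each edge, given the states of all the others, is open with probability at least $1/2$. Let $1/2+\delta$ be the density of open edges. We show that the percolation probability lies between $\delta^C$ and $C\delta^{1/C}$, where $C$ is an absolute constant. No independence, mixing or correlation inequality is assumed. In particular, the critical product measure is the only measure of this kind that fails to percolate.
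\end{abstract}

\section{Introduction}

We begin with some notation; Grimmett~\cite{Grimmett} may be consulted for background. A \emph{configuration} is a set of edges of the square lattice $\Z^2$, the \emph{open} edges, and a \emph{bond percolation measure} is a probability measure $\mu$ on configurations. The components of the graph formed by the open edges are the \emph{open clusters}, and $\theta(\mu)$ is the probability that the cluster of the origin is infinite. The basic example is the measure $\Pr_p$, under which edges are open independently with probability $p$. Harris~\cite{Harris} proved in 1960 that $\theta(\Pr_{1/2})=0$, and Kesten~\cite{Kesten} proved in 1980 that $\theta(\Pr_p)>0$ for $p>1/2$. Bollob\'as and Riordan~\cite{BR} found a short proof of both results.

Kesten's Theorem says that a bias towards open edges creates an infinite cluster, provided that the bias is the same everywhere. Several authors have studied uneven biases. The method of Aizenman and Grimmett~\cite{AG} (see also~\cite{BBR}) applies when the biased edges leave only bounded gaps. At the other extreme, Zhang~\cite{Zhang} showed that raising the probabilities along one line to some $p<1$ does not produce percolation. Duminil-Copin, Hil\'ario, Kozma and Sidoravicius~\cite{DHKS} proved that a bias on independently chosen columns does, even if the other edges are made slightly subcritical. Recently, Borel, S\'a, Sanchis and Silva~\cite{BSSS} studied sites reinforced at the intersections of randomly spaced lines, and Leproult and Vares~\cite{LV} treated critical oriented percolation reinforced along random lines. In each of these papers on random reinforcement, the reinforced set has a prescribed form, and the states are independent once this set is given.

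Here we shall make neither assumption. Let us call $\mu$ \emph{favourable} if it is invariant under the translations of $\Z^2$ and, for every edge $e$,
\[
 \mu(e\text{ is open}\mid\text{the states of all other edges})\ge 1/2
 \quad\text{almost surely}.
\]
Define the \emph{excess} $\delta=\delta(\mu)\in[0,1/2]$ by letting $1/2+\delta$ be the average of the probabilities that a given horizontal edge and a given vertical edge are open. Our main result (Theorems~\ref{th_upper} and~\ref{th_lower}) is that there is an absolute constant $C$ such that every favourable measure satisfies
\begin{equation}\label{main}
 \delta^{C}\le\theta(\mu)\le C\delta^{1/C}.
\end{equation}
The excess vanishes only for $\mu=\Pr_{1/2}$, so this is the only favourable measure that does not percolate. Taking $\mu=\Pr_p$ we recover the Harris--Kesten Theorem. The upper bound in \eqref{main} is easy, and almost all of the paper concerns the lower bound.

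If $(p_e)$ is any stationary random field with values in $[1/2,1]$, then opening each edge $e$ independently with probability $p_e$ gives a favourable measure. Even in this case, we know of no earlier proof that $\delta>0$ implies $\theta(\mu)>0$ without further conditions on the field. There are many other favourable measures. For instance, pair off the edges periodically, condition $\Pr_{1/2}$ on each pair containing an open edge, and apply a random translation.

There are two obstacles to proving \eqref{main}. The bias may be absent from large regions of all sizes, and it may depend on the configuration, so that it could vanish exactly at the edges where it would have mattered. An entropy argument deals with the first: seen from a typical biased edge, the bias is evenly spread at all but $O(\log(1/\delta))$ scales. For the second we resample almost all the edges, which can only decrease $\theta$. What remains of the bias is strong enough to force crossings of rectangles, but is almost uncorrelated with the locations of the important edges. To show that an evenly spread set meets these locations we use the spectral sample, as did Garban, Pete and Schramm~\cite{GPS} in their work on resampling a fixed set of edges. Galicza and Pete~\cite{GP} exploited translations of the spectral sample as a whole. We shall translate its pieces independently, which a theorem of Schramm and Smirnov~\cite{SS} allows us to do.

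Section~\ref{sec_prelim} collects the results that we quote. The upper bound is proved in Section~\ref{sec_H}, and the entropy argument is given in Section~\ref{sec_reg}. The crossing estimate occupies Section~\ref{sec_cross}, and the lower bound is deduced in Section~\ref{sec_K}. In the final section we show that the hypotheses cannot be weakened in the obvious ways, and that the lower bound cannot be made linear in $\delta$.

\section{Preliminaries}\label{sec_prelim}

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line, and $|x|$ is the maximum norm. The \emph{base} $x_e$ of an edge $e$ is its left or lower end. For a rectangle $R$ that is not a square, $L(R)$ is the event that an open path in $R$ joins its two short sides. A \emph{brick of size $n$} is a $3n$ by $n$ or $n$ by $3n$ rectangle.

We shall use the following classical facts, for which see~\cite{BR,Grimmett}. Increasing events are positively correlated under any product measure (Harris' Lemma). Under $\Pr_{1/2}$, a square is crossed from left to right with probability at least $1/2$. By the Russo--Seymour--Welsh (RSW) Theorem there is a $c_0>0$ with $\Pr_{1/2}(L(R))\ge c_0$ for all rectangles of aspect ratio at most $8$, and the origin is joined to distance $n$ with probability at most $Cn^{-c}$.

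A function $g$ of the states of finitely many edges has a Fourier expansion $g=\sum_S\hat g(S)\chi_S$, where $\chi_S(\omega)=(-1)^{|S\setminus\omega|}$. Norms are taken with respect to $\Pr_{1/2}$. If $g$ takes the values $\pm1$, its \emph{spectral sample} is the random set equal to $S$ with probability $\hat g(S)^2$. By the Cauchy--Schwarz inequality, the spectral samples of two such functions $g$, $g'$ are at total variation distance at most $\|g-g'\|_2$.

Let $\rho=(\rho_e)$ be a family of numbers in $[0,1]$. A \emph{$\rho$-copy} of a configuration is obtained by keeping the state of each edge $e$ with probability $\rho_e$, and otherwise replacing it by the toss of a fair coin, independently for different edges. Averaging a function over $\rho$-copies multiplies $\hat g(S)$ by $\prod_{e\in S}\rho_e$. In particular, the average has variance at most $\max_e\rho_e^2\,\|g\|_2^2$. The inequality of Bonami~\cite{Bonami} and Beckner~\cite{Beckner} states that
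\[
 \sum_S r^{2|S|}\hat g(S)^2\le\|g\|_{1+r^2}^2\qquad(0\le r\le1).
\]
We need the following consequence, of a type going back to Ahlswede and G\'acs~\cite{AhG}.

\begin{lemma}\label{l_weak}
Let $\sigma_0$ have law $\Pr_{1/2}$ on a finite set of edges, and let $Z$ be a $\rho$-copy of $\sigma_0$, where all $\rho_e\le r\le1/2$. Let $X$ be a function of $Z$ and of independent randomness, taking at most $V$ values. Then
\[
 \E\sum_x\bigl|\Pr(X=x\mid\sigma_0)-\Pr(X=x)\bigr|\le\bigl(V^{2r^2}-1\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Suppose that $\pi_x=\Pr(X=x)>0$. Applying the inequality above to the $[0,1]$-valued function $\Pr(X=x\mid Z)$ gives
\[
 \E\bigl[\Pr(X=x\mid\sigma_0)^2\bigr]\le\pi_x^{2/(1+r^2)}\le\pi_x^{2-2r^2}.
\]
Thus the term for $x$ has expectation at most $\pi_x\psi(1/\pi_x)$, where $\psi(y)=(y^{2r^2}-1)^{1/2}$. As $\psi$ is concave and increasing on $[1,\infty)$, the sum is at most $\psi(V)$.
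\end{proof}

The spectral sample of a brick $R$ is that of the function equal to $1$ on $L(R)$ and to $-1$ otherwise. Let $\alpha_4(r,n)$ be the $\Pr_{1/2}$-probability that the annulus with radii $r$ and $n$ is crossed by four arms, alternately open and dual. Write $\alpha_4(n)=\alpha_4(1,n)$ and $s_n=n^2\alpha_4(n)$. The first deep result we need is due to Garban, Pete and Schramm~\cite{GPS}.

\begin{theorem}\label{th_GPS}
Let $\cS$ be the spectral sample of a brick $R$ of size $n$. There is an absolute constant $\beta\in(0,1)$ for which $s_n\ge cn^\beta$ and the following hold.

\emph{(i)} For every $\eps>0$ there is a $b$ such that, for all large $n$, with probability at least $1-\eps$ either $\cS=\emptyset$ or $s_n/b\le|\cS|\le bs_n$.

\emph{(ii)} If $e$ and $f$ are at distance at least $n/b$ from the boundary of $R$, then
\[
 \Pr(e,f\in\cS)\le C_b\,\frac{s_n^2}{n^4}\Bigl(\frac{n}{1+|x_e-x_f|}\Bigr)^{2-\beta},
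\]
where $C_b$ depends only on $b$.
\end{theorem}

Part (i) is \cite[Theorem 7.4]{GPS}. The rest follows from standard facts recalled in \cite[Sections 1 and 2]{GPS}. Indeed, $\Pr(e,f\in\cS)$ equals the probability that $e$ and $f$ are both pivotal, which is at most $C_b\,\alpha_4(r)^2\alpha_4(r,n)$ with $r=\min\{1+|x_e-x_f|,n\}$, and we have $\alpha_4(r)\alpha_4(r,n)\le C\alpha_4(n)$ and $\alpha_4(r,n)\ge c(r/n)^{2-\beta}$. From now on we set
\[
 \kappa=\beta/8.
\]

A \emph{quad} $Q$ is a homeomorphism from $[0,1]^2$ into the plane. It is \emph{crossed} if the open edges contain a curve in its image joining the images of the left and right sides. The second deep result is the gluing theorem of Schramm and Smirnov \cite[Proposition 4.1]{SS}. We state it together with the continuity of crossing events, a consequence of the RSW Theorem for which see \cite[Lemma 5.1 and Appendix A]{SS}.

\begin{theorem}\label{th_SS}
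Let $\eps>0$, and consider the measure $\Pr_{1/2}$.

\emph{(i)} Let $Q$ be a rectangle, and let $\Gamma$ be a finite union of line segments meeting the boundary of $Q$ in finitely many points. There are quads $Q_1,\dots,Q_h$ disjoint from $\Gamma$ and a Boolean function $\Phi$ such that, for all large $n$, with probability at least $1-\eps$ the crossing indicator of $nQ$ equals $\Phi$ applied to those of $nQ_1,\dots,nQ_h$.

\emph{(ii)} For every quad $Q$ there is a $\gamma>0$ such that, for all large $n$ and all quads $Q'$ within uniform distance $\gamma$ of $Q$, the crossing indicators of $nQ$ and $nQ'$ agree with probability at least $1-\eps$.
\end{theorem}

\section{A uniform version of Harris' Theorem}\label{sec_H}

Fix a favourable measure $\mu$ with excess $\delta$. The hypothesis on conditional probabilities will be used only through the next lemma. Given $\rho$, let $\Pr^\sigma$ be the law of a $\rho$-copy of the configuration $\sigma$. This is the product measure in which $e$ is open with probability $(1+\rho_e)/2$ if $e\in\sigma$, and $(1-\rho_e)/2$ otherwise.

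\begin{lemma}\label{l_couple}
There is a translation-invariant pair of random configurations $\sigma_0\subset\sigma$ with laws $\Pr_{1/2}$ and $\mu$. Moreover, $\theta(\mu)\ge\E\,\theta(\Pr^\sigma)$ for every deterministic family $\rho$.
\end{lemma}

\begin{proof}
Reveal the edges of $\sigma$ one at a time. Each is open with conditional probability at least $1/2$, so there is a coupling with $\sigma_0\subset\sigma$. To make it invariant, average it over the translations in a large box and pass to a subsequential limit.

Let $A$ be an increasing event depending on finitely many edges. Condition on which of these edges are kept in forming the $\rho$-copy, and on their states. By the same argument, the states in $\sigma$ of the remaining ones dominate fair coins. Hence $\mu(A)\ge\E\,\Pr^\sigma(A)$. Now let $A$ be the event that the origin is joined to distance $n$, and let $n\to\infty$.
\end{proof}

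For configurations $\sigma_0\subset\sigma$, let $\eta=\{x_e:e\in\sigma\setminus\sigma_0\}$. For the pair in Lemma~\ref{l_couple}, $\eta$ is a translation-invariant random set of vertices, and
\begin{equation}\label{lambda}
 \delta\le\lambda\le2\delta,\qquad\text{where }\lambda=\Pr(0\in\eta).
\end{equation}

\begin{theorem}\label{th_upper}
Every favourable measure $\mu$ with excess $\delta$ has $\theta(\mu)\le C\delta^{c}$.
\end{theorem}

\begin{proof}
If $\eta$ misses $[-n,n]^2$, then $\sigma$ and $\sigma_0$ agree there. Hence $\theta(\mu)\le Cn^{-c}+2\delta(2n+1)^2$. Take $n=\lceil\delta^{-1/3}\rceil$, or let $n\to\infty$ if $\delta=0$.
\end{proof}

\section{Regular squares}\label{sec_reg}

From now on, a \emph{square of side $N$} is a set of vertices $B=z+[0,N)^2$, where $z\in\Z^2$ and $N$ is a power of two. Its \emph{dyadic subsquares} are obtained by repeated quartering. Given $\eta\subset\Z^2$, the \emph{density} of $B$ is $D(B)=|\eta\cap B|/N^2$.

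Call a point $x\in\eta\cap B$ \emph{light} in $B$ if every dyadic subsquare $B'$ of $B$ containing $x$ satisfies
\[
 D(B')\le(N/N')^{\kappa}D(B),
\]
where $N'$ is the side of $B'$. Let $K\le N$ be a power of two. We say that $B$ is \emph{$K$-regular} if $D(B)>0$ and each dyadic subsquare of side $N/K$ contains at least $\frac12D(B)(N/K)^2$ points that are light in $B$. Taking $B'$ to be a single light point, we see that a $K$-regular square has $D(B)\ge N^{-\kappa}$.

The next lemma shows that irregularity is rare, by counting entropy scale by scale. Such counts are familiar in fractal geometry; see, for example,~\cite{HS}.

\begin{lemma}\label{l_entropy}
Let $\eta$ be a translation-invariant random set with $\Pr(0\in\eta)=\lambda>0$, and let $K=2^q$, $q\ge1$. For a square $B$ of side $2^j$, set
\[
 u_j=\E\bigl[D(B)\,1_{\{B\text{ is not $K$-regular}\}}\bigr].
\]
Then $\sum_{j\ge q}u_j\le C_K\lambda\log(1/\lambda)$, where $C_K$ depends only on $K$.
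\end{lemma}

\begin{proof}
Choose $\gamma>0$ with $\gamma q<1/4$ and $4^\gamma(1+\gamma)\le2^\kappa$. Call a square $B$ \emph{uneven} if the density of one of its quarters differs from $D(B)$ by more than $\gamma D(B)$.

Pick $x$ uniformly from $[0,2^T)^2$, independently of $\eta$, and let $\mathbb Q$ be the law of $(\eta,x)$ given that $x\in\eta$. Let $B_j$ be the dyadic subsquare of side $2^j$ containing $x$. Then $\mathbb Q(B_j\text{ is not $K$-regular})=u_j/\lambda$. Given $\eta$ and $B_j$, the point $x$ is uniform in $\eta\cap B_j$. The conditional mean of $\log(D(B_{j-1})/D(B_j))$ is therefore $\sum_{i=1}^4\pi_i\log(4\pi_i)$, where the $\pi_i$ are the proportions of $\eta\cap B_j$ in the four quarters. This is non-negative, and by Pinsker's inequality it is at least $\gamma^2/8$ if $B_j$ is uneven. Summing over $1\le j\le T$, the number $H$ of uneven squares $B_j$ satisfies
\[
 \frac{\gamma^2}{8}\,\E_{\mathbb Q}H\le\E_{\mathbb Q}\log\frac1{D(B_T)}
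 \le\log\E_{\mathbb Q}\frac1{D(B_T)}\le\log\frac1\lambda.
\]

Call $x$ \emph{unsteady at $j$} if, for some $1\le i\le j$, more than $\gamma i$ of the squares $B_j,\dots,B_{j-i+1}$ are uneven. Working greedily downwards, we may cover all such $j$ by disjoint intervals $[j-i+1,j]$ of this kind. Thus $x$ is unsteady at no more than $H/\gamma$ values of $j$. If $x$ is not unsteady at $j$, then
\[
 D(B_{j-i})\le4^{\gamma i}(1+\gamma)^iD(B_j)\le2^{\kappa i}D(B_j)
\]
for all $i\le j$, so $x$ is light in $B_j$.

Suppose that $j\ge q$ and $B_j$ is not $K$-regular. We claim that a proportion at least $1/(4K^2)$ of the points of $\eta\cap B_j$ are unsteady at $j$. If $B_j$ has an uneven dyadic subsquare of side greater than $2^j/K$, take a largest one. Its density is at least $(1-\gamma)^qD(B_j)\ge\frac34D(B_j)$, and all its points are unsteady at $j$, since $\gamma q<1$. Otherwise, all dyadic subsquares of side $2^j/K$ have density at least $\frac34D(B_j)$. In one of them, the points that are not light then have density at least $\frac14D(B_j)$. This proves the claim, and hence
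\[
 \sum_{j=q}^T\frac{u_j}{\lambda}\le4K^2\,\frac{\E_{\mathbb Q}H}{\gamma}\le\frac{32K^2}{\gamma^3}\log\frac1\lambda.
\]
Letting $T\to\infty$ gives the result.
\end{proof}

\section{Crossing bricks in a regular square}\label{sec_cross}

We say that a brick $R$ of size $n$ \emph{belongs to} the square $B=z+[0,4n)^2$ if its corners lie in $z+\{0,n,\dots,4n\}^2$. In this situation, let $A$ be the set of points $x$ that are light in $B$ and for which $x+[0,1]^2$ lies in the interior of $R$. Let $W$ be the set of all edges with base in $A$. In the first lemma the set $\eta$, and hence $W$, is deterministic.

\begin{lemma}\label{l_spec}
For every $\eps>0$ there is a power of two $K\ge16$ such that the following holds for all large $n$. If a brick $R$ of size $n$ belongs to a $K$-regular square $B$, then with probability at least $1-\eps$ its spectral sample $\cS$ is either empty or satisfies
\[
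 |\cS|\le n^{\kappa/2}s_n\qquad\text{and}\qquad|\cS\cap W|\ge n^{-3\kappa/2}s_n.
\]
\end{lemma}

\begin{proof}
We may take $R=[0,3n]\times[0,n]$, and it suffices to obtain probability $1-6\eps$. Let $g$ be the $\pm1$ indicator of $L(R)$, and put $a=D(B)$ and $\ell=4n/K$. We shall choose constants $b$, $J$ and $K$, in this order.

Call a set $S$ of edges of $R$ \emph{standard} if $s_n/b\le|S|\le bs_n$ and $S$ is at distance at least $n/b$ from the boundary of $R$. By Theorem~\ref{th_SS}(ii), $g$ is close in $L^2$ to the corresponding function for a slightly smaller concentric rectangle. With Theorem~\ref{th_GPS}(i), this lets us choose $b$ so that $\cS$ is empty or standard with probability at least $1-\eps$. Since $a\ge(4n)^{-\kappa}$, it remains to show that
\begin{equation}\label{want}
 \Pr\bigl(|\cS\cap W|<a|\cS|/16\bigr)\le5\eps.
\end{equation}

Let $\Gamma$ be the union of the boundaries of those sets $(z+[-\frac12,\frac12]^2)/J$, $z\in\Z^2$, that meet $[0,3]\times[0,1]$. We refer to the components of the complement of $n\Gamma$ as \emph{cells}, assigning each point of $n\Gamma$ to an adjacent cell. By Theorem~\ref{th_SS}(i) there is a $\pm1$-valued function $\tilde g$ with $\|g-\tilde g\|_2\le\eps$ that is a fixed function of the crossings of quads $nQ_1,\dots,nQ_h$, each lying inside one cell.

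Given a vector $\tau_i\in\{0,\dots,2\ell-1\}^2$ for each cell $i$, define $\tilde g_\tau$ in the same way as $\tilde g$, after translating the quads in cell $i$ by $\tau_i$. If $K$ is large enough, then the translated quads stay well inside their cells, and $\|\tilde g_\tau-\tilde g\|_2\le\eps$ for all $\tau$ by Theorem~\ref{th_SS}(ii). The spectral sample of $\tilde g_\tau$ is that of $\tilde g$, with its part in cell $i$ translated by $\tau_i$.

Now take the $\tau_i$ independent and uniform. For a set $S$ of edges, let
\[
 Y(S)=\bigl|\{e\in S:x_e+\tau_{i(e)}\in A\}\bigr|,
\]
where $i(e)$ is the cell containing $x_e$. Comparing the spectral samples of $g$ and $\tilde g_\tau$, and then those of $\tilde g$ and $g$, we obtain
\begin{equation}\label{shift}
 \Pr\bigl(|\cS\cap W|<a|\cS|/16\bigr)\le\Pr\bigl(Y(\cS)<a|\cS|/16\bigr)+3\eps.
\end{equation}

Fix a standard set $S$. We may assume that $2\ell+2<n/b$. For $e\in S$, the set $x_e+[0,2\ell)^2$ contains a dyadic subsquare of $B$ of side $\ell$, and so at least $a\ell^2/2$ points of $A$. Thus $\E Y(S)\ge a|S|/8$. Different cells contribute independently to $Y(S)$, so
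\[
 \operatorname{Var}Y(S)\le\sum_{e,f\in S,\ |x_e-x_f|\le n/J}\Pr(x_e+\tau_1\in A,\ x_f+\tau_1\in A).
\]
Apply Chebyshev's inequality, use $|S|\ge s_n/b$, and average over $S$ by Theorem~\ref{th_GPS}(ii). The probability that $\cS$ is standard and $Y(\cS)<a|\cS|/16$ is then at most
\begin{equation}\label{energy}
 \frac{C_b'}{a^2n^4}\sum_{x,y\in A,\ |x-y|\le n/J}\Bigl(\frac n{1+|x-y|}\Bigr)^{2-\beta}.
\end{equation}
Now $|A|\le16an^2$. Also, by the definition of a light point, if $r\le4n$ is a power of two then at most $9ar^2(4n/r)^\kappa$ points of $A$ lie within distance $r$ of a given point. Summing over the powers of two up to $2n/J$, we find that \eqref{energy} is at most $C_b''J^{-(\beta-\kappa)}$. The constant depends only on $b$, so we could have chosen $J$ to make this at most $\eps$. Together with \eqref{shift} and the choice of $b$, this proves \eqref{want}.
\end{proof}

Only one of the two edges based at a point of $\eta$ need lie in $\sigma\setminus\sigma_0$. To pass to both, we use a local modification in the manner of Aizenman and Grimmett~\cite{AG}. Write $I_e$ for the probability that $e$ is pivotal for $L(R)$.

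\begin{lemma}\label{l_local}
Consider a product measure with all edge probabilities in $[1/4,3/4]$. If $e$ and $f$ are sides of a face $F$ lying in the interior of the brick $R$, then $I_f\le4^{12}I_e$.
\end{lemma}

\begin{proof}
It is enough to show that, whenever $f$ is pivotal, we can make $e$ pivotal by changing only the twelve edges meeting $F$. Close $f$. There are now open paths from the two short sides of $R$ to $F$, lying in different clusters of $R$. Stop them at their first vertices $x$ and $y$ on $F$, noting that $x\ne y$. Close all edges meeting $F$ except the last edges of these two paths, and then open the arc of the boundary of $F$ from $x$ to $y$ that contains $e$.
\end{proof}

We come to the key lemma. Note that the exceptional set of configurations $\sigma_0$ does not depend on $\sigma$, so $\sigma$ may be chosen after looking at $\sigma_0$.

\begin{lemma}\label{l_cross}
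There are a power of two $K\ge16$ and an $n_0$ with the following property. Let $n\ge n_0$ be a power of two, let $R$ be a brick of size $n$, and suppose that $n^{-4\kappa}\le\rho_e\le n^{-2\kappa}$ for all edges $e$ of $R$. Then there is an event $\cT_R$ with $\Pr_{1/2}(\cT_R)\ge1-n^{-\kappa/3}$ such that
\[
 \Pr^\sigma(L(R))\ge1-1/800
\]
whenever $\sigma_0\in\cT_R$, $\sigma\supset\sigma_0$, and $R$ belongs to a square that is $K$-regular for the corresponding set $\eta$.
\end{lemma}

\begin{proof}
Choose $0<\eps<c_0/2$ with $20\eps/c_0^2\le1/1600$, and let $K$ be given by Lemma~\ref{l_spec}. We consider only edges of $R$, and take $n$ large. Let $g$ be the $\pm1$ indicator of $L(R)$, let $\cS$ be its spectral sample, and put
\[
 t=n^{2\kappa}/s_n,\qquad v=4^{-13}n^{-4\kappa}.
\]
Since $s_n\ge cn^{8\kappa}$, we have $v/t\to\infty$.

We first define $\cT_R$. Let $\sigma_0$ have law $\Pr_{1/2}$, and let $Z$ be a $2\rho$-copy of $\sigma_0$. Independently, let $U$ and $\xi$ be independent sets of edges with law $\Pr_{1/2}$. Let $\omega$ agree with $Z$ on $U$ and with $\xi$ off $U$. Given $\sigma_0$, the law of $\omega$ is $\Pr^{\sigma_0}$. For fixed $U$ and $Z$, write $g(\omega)=g_{U,Z}(\xi)$. Draw a spectral sample of $g_{U,Z}$, and keep each of its edges independently with probability $t$ to form a set $X$. Since
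\[
 \E\bigl[\hat g_{U,Z}(S)^2\mid U\bigr]=\sum_{S':\,S'\setminus U=S}\hat g(S')^2,
\]
the unconditional law of $X$ is that of $\cS$ with each edge kept with probability $t/2$.

Let $X^*=X$ if $|X|\le n^{3\kappa}$, and $X^*=\emptyset$ otherwise. Let $\nu$ be the law of $X^*$, and $\nu_{\sigma_0}$ its law given $\sigma_0$. We take $\cT_R$ to be the set of $\sigma_0$ for which
\[
 d_{\rm TV}(\nu_{\sigma_0},\nu)\le\eps\qquad\text{and}\qquad
 \bigl|\E[g(\omega)\mid\sigma_0]-\hat g(\emptyset)\bigr|\le\eps.
\]
The set $X^*$ takes at most $\exp(Cn^{3\kappa}\log n)$ values. Lemma~\ref{l_weak}, with $r=2n^{-2\kappa}$, shows that the total variation distance has mean at most $C(n^{-\kappa}\log n)^{1/2}$. Also, $\E[g(\omega)\mid\sigma_0]$ has variance at most $n^{-4\kappa}$. Hence $\Pr_{1/2}(\cT_R)\ge1-n^{-\kappa/3}$.

Now fix $\sigma_0\in\cT_R$, together with $\sigma$ and a regular square as in the statement. This fixes $A$ and $W$. Since $\Pr(\cS=\emptyset)=\hat g(\emptyset)^2$, Lemma~\ref{l_spec} and the choice of $t$ show that the family of sets disjoint from $W$ has $\nu$-measure at most $\hat g(\emptyset)^2+2\eps$. Consequently,
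\begin{equation}\label{miss}
 \Pr(X\cap W=\emptyset\mid\sigma_0)\le\Pr(X^*\cap W=\emptyset\mid\sigma_0)\le\hat g(\emptyset)^2+3\eps.
\end{equation}

By a \emph{trial} we mean the following: mark each edge of $W$ independently with probability $t$, and replace the states in $\omega$ of the marked edges outside $U$ by fair coins. Let $G$ be the expected value of $g$ after a trial, given $U$, $Z$ and $\xi$. Then
\[
 G=\sum_S\hat g_{U,Z}(S)(1-t)^{|S\cap W|}\chi_S(\xi).
\]
Thus $\E[G\mid\sigma_0]=\E[g(\omega)\mid\sigma_0]$, and by Parseval's identity $\E[G^2\mid\sigma_0]$ is at most the left-hand side of \eqref{miss}. Given $\sigma_0$, therefore, $G$ has mean at least $-1+2c_0-\eps$ and variance at most $5\eps$. So $G\ge-1+c_0$ with probability at least $1-20\eps/c_0^2$. When this holds, a trial produces a crossing with probability at least $c_0/2$.

Perform $\lfloor v/t\rfloor$ independent trials, each starting from $\omega$, and let $\zeta$ be the set of edges marked at least once. If some trial produces a crossing, then $L(R)$ holds in $\omega\cup\zeta$. As $v/t\to\infty$, this has probability at least $1-1/800$. Writing $\mathbf p$ for the vector of edge probabilities of $\Pr^{\sigma_0}$, it follows that $L(R)$ has probability at least $1-1/800$ when the edge probabilities are $\mathbf p+v1_W$.

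Finally, for each $x\in A$ choose an edge $e(x)\in\sigma\setminus\sigma_0$ with base $x$. For $0\le y\le1$, consider the edge probabilities
\[
 \mathbf p+(1-y)v1_W+y\sum_{x\in A}\rho_{e(x)}1_{\{e(x)\}},
\]
all of which lie in $[1/4,3/4]$. By Russo's formula and Lemma~\ref{l_local}, the derivative in $y$ of the probability of $L(R)$ is at least
\[
 \sum_{x\in A}\bigl(\rho_{e(x)}-2\cdot4^{12}v\bigr)I_{e(x)}\ge0.
\]
At $y=1$ the edge probabilities are at most those of $\Pr^\sigma$, so the lemma follows.
\end{proof}

\section{A uniform version of Kesten's Theorem}\label{sec_K}

Fix $K$ as in Lemma~\ref{l_cross}, and write `regular' for `$K$-regular'. As in~\cite{BR}, we shall assemble an infinite path from crossings of rectangles whose sizes double. To make the failure probabilities summable we use a renormalization step of the kind introduced in~\cite{ACCFR}.

\begin{theorem}\label{th_lower}
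There is an absolute constant $C$ such that every favourable measure $\mu$ with excess $\delta$ has $\theta(\mu)\ge\delta^C$.
\end{theorem}

\begin{proof}
We may assume that $\delta>0$. Let $\sigma_0$, $\sigma$, $\eta$ and $\lambda$ be as in Section~\ref{sec_H}, and put $\Lambda=1+\log(1/\lambda)$. Let $k_0$ be the least even integer exceeding $C_1\Lambda$, where $C_1$ is a sufficiently large absolute constant. Set $\rho_e=0$ if $|x_e|\le2^{k_0+1}$, and $\rho_e=|x_e|^{-2\kappa}$ otherwise.

For $k\ge k_0$, let $R_k$ be $[2^k,2^{k+1}]\times[-2^{k+2},2^{k+2}]$ if $k$ is even, and the reflection of this rectangle in the diagonal if $k$ is odd. Long crossings of $R_k$ and $R_{k+1}$ must meet. Put $f_k=1-\Pr^\sigma(L(R_k))$.

Let $M=2^{k_0+1}$. An $M$ by $M$ square is crossed with $\Pr_{1/2}$-probability at least $1/2$, and there are $M+1$ possible starting points. So with $\Pr^\sigma$-probability at least $1/(2M+2)$, the origin is joined inside $[0,M]\times[-M,M]$ to the right side of this rectangle. Such a path meets every long crossing of $R_{k_0}$. Lemma~\ref{l_couple} and Harris' Lemma now give
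\begin{equation}\label{product}
 \theta(\mu)\ge2^{-k_0-3}\,\E\prod_{k\ge k_0}(1-f_k).
\end{equation}

We next measure how regular $\eta$ is at scale $2^k$. Choose $z_k$ uniformly from the vertices of $[0,2^k)^2$, independently of everything else, and let
\[
 \Delta_k=[-2^{k+3},2^{k+3})^2-z_k.
\]
For $0\le m<\log_2k$, the \emph{$m$-grid} is the grid of spacing $n_{k,m}=2^{k+2-2m}$ through the lower left corner of $\Delta_k$. Let $\cB_{k,m}$ be the family of squares of side $4n_{k,m}$ contained in $\Delta_k$ whose lower left corners are on the $m$-grid. Thus $\cB_{k,0}=\{\Delta_k\}$ and $|\cB_{k,m}|\le16^{m+1}$. Let $m_k$ be the least $m<\log_2k$ for which some square of $\cB_{k,m}$ is not regular, with $m_k=\lceil\log_2k\rceil$ if there is none.

Each $B'\in\cB_{k,m+1}$ lies in some $B\in\cB_{k,m}$, and is a union of dyadic subsquares of $B$ having $1/16$ of its side. If $B$ is regular, then $D(B')\ge D(B)/2$. Hence, if $m_k=m<\log_2k$, some $B\in\cB_{k,m}$ is not regular and has $D(B)\ge2^{-m}D(\Delta_k)$. Relative to $\Delta_k$, the origin is uniformly distributed in a square occupying $1/256$ of the area. By translation invariance, then,
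\[
 \Pr(0\in\eta,\ m_k=m)\le256\,\E\bigl[D(\Delta_k)1_{\{m_k=m\}}\bigr]\le C\,32^m\,u_{k+4-2m}.
\]
Writing $\phi(m)=2^{-2^{m-4}}$, we deduce from Lemma~\ref{l_entropy} that
\begin{equation}\label{sum}
 \E\Bigl[\sum_{k\ge k_0}\phi(m_k)\Bigm|0\in\eta\Bigr]
 \le\sum_{k\ge k_0}2^{-k/16}+C\sum_{m\ge0}32^m\phi(m)\log\frac1\lambda\le C\Lambda.
\end{equation}

Our next aim is to bound $f_k$ in terms of $\phi(m_k)$. Let $k\ge k_0+3$ and $3\le m<\log_2k$. By a \emph{$(k,m)$-brick} we mean a brick of size $n=n_{k,m}$ with corners on the $m$-grid, all of whose points are within distance $2^{k-1}$ of $R_k$. Such a brick belongs to a square of $\cB_{k,m}$. Since $2^k/k^2\le n\le2^{k-4}$, its edges satisfy $n\le|x_e|\le n^2$, so Lemma~\ref{l_cross} applies to it.

Let $\cT$ be the event that $\sigma_0\in\cT_R$ for all these bricks $R$, and that $\Pr^{\sigma_0}(L(R_k))\ge c_0/2$ for all $k\ge k_0$. For each $k$ there are at most $Ck^4$ bricks to consider, and $\Pr^{\sigma_0}(L(R_k))$ has mean at least $c_0$ and variance at most $2^{-4\kappa k}$. Hence, if $C_1$ is large enough,
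\begin{equation}\label{typical}
 \Pr(\cT^c)\le C2^{-\kappa k_0/4}\le\lambda/4.
\end{equation}

Let $w_m$ be the largest value of $1-\Pr^\sigma(L(R))$ over all $(k,m)$-bricks $R$. For $m\ge4$, a $(k,m-1)$-brick measures $12n$ by $4n$, with $n=n_{k,m}$. Consider the two disjoint $12n$ by $n$ strips along its long sides. Each is crossed lengthwise if $19$ suitable $(k,m)$-bricks are: ten lying along the strip, and nine perpendicular to it that link consecutive crossings. As $\Pr^\sigma$ is a product measure, $w_{m-1}\le(19w_m)^2$, so $400w_{m-1}\le(400w_m)^2$.

Suppose that $\cT$ holds and $m_k\ge4$. All squares of $\cB_{k,m_k-1}$ are regular, so $400w_{m_k-1}\le1/2$ by Lemma~\ref{l_cross}. Therefore $w_3\le\phi(m_k)$. Linking crossings of a bounded number of $(k,3)$-bricks in the same way gives a long crossing of $R_k$, so
\[
 f_k\le C\phi(m_k)\qquad\text{on $\cT$, for }k\ge k_0+3.
\]
This bound holds trivially when $m_k\le3$. On $\cT$ we also have $f_k\le1-c_0/2$ for every $k\ge k_0$, and hence $1-f_k\ge\exp(-Cf_k)$.

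By \eqref{sum}, \eqref{typical} and Markov's inequality, with probability at least $\lambda/4$ the event $\cT$ holds and $\sum_k\phi(m_k)\le C\Lambda$. The product in \eqref{product} is then at least $\exp(-C\Lambda)$. Since $k_0\le C\Lambda$, we conclude that $\theta(\mu)\ge\exp(-C\Lambda)$. By \eqref{lambda} and the bound $\delta\le1/2$, this is at least a fixed power of $\delta$.
\end{proof}

Theorems~\ref{th_upper} and~\ref{th_lower} establish \eqref{main}. They also show that one can tell whether a configuration percolates by counting its edges. Let $d(\omega)$ be the upper limit, as $n\to\infty$, of the proportion of edges of $[-n,n]^2$ that are open in $\omega$.

\begin{corollary}
Under any favourable measure, almost surely $\omega$ has an infinite open cluster if and only if $d(\omega)>1/2$. In particular, let $(p_e)$ be a stationary ergodic field with values in $[1/2,1]$, and open each edge $e$ independently with probability $p_e$. Then there is almost surely an infinite open cluster, unless $p_e=1/2$ almost surely for every $e$.
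\end{corollary}

\begin{proof}
Both $d(\omega)$ and the existence of an infinite cluster are unaffected by translations and by changing one edge. Conditioning on either way in which the equivalence could fail would therefore give a favourable measure $\mu'$. By the ergodic theorem, $1/2+\delta(\mu')$ is the mean of $d$ under $\mu'$. So we would have either $\delta(\mu')>0$ and $\theta(\mu')=0$, or $\delta(\mu')=0$ and $\theta(\mu')>0$, contrary to \eqref{main}. In the setting of the second statement, $d$ is almost surely the mean edge probability.
\end{proof}

\section{Limitations and extensions}

Three simple examples show why the hypotheses are needed. First, the constant $1/2$ cannot be replaced by any $p<1/2$, even if the density of open edges is close to $1$. For each $k\ge k_1$, take an independent, uniformly shifted square grid of spacing $4^k$, and thicken its lines to corridors of width $2^k$. Open the edges in corridors independently with probability $p$, and open all the others. The density tends to $1$ as $k_1\to\infty$. By exponential decay below $1/2$ (see~\cite{Grimmett}), the probability that the origin is joined across the surrounding corridors of width $2^k$ tends to $0$, so $\theta=0$. Thus the strict decrease of the critical point found in~\cite{AG,DHKS} has no analogue in our generality.

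Second, it is not enough that $\mu$ stochastically dominate $\Pr_{1/2}$. Starting from $\Pr_{1/2}$, open the top side of each face whose other three sides are open. This raises the density without changing the vertex set of any cluster.

Third, translation invariance cannot be replaced by a condition on the density. Toss fair coins in square annuli of radius $4^k$ and width about $4^k/\log\log k$, for large $k$, and open all other edges. Then $d(\omega)=1$. By the RSW Theorem the $k$th annulus blocks all open paths with probability at least $(\log k)^{-C}$, so almost surely all clusters are finite.

For product measures one has $\theta(\Pr_p)\ge c(p-1/2)$ (see~\cite{Grimmett}), and one might hope that $\theta(\mu)\ge c\delta$ for all favourable $\mu$. This is false. Fix a large power of two $N$. Cut a square of side $N^T$ into $N^2$ equal squares, discard the outer ring of these, and repeat inside each remaining square, for $T$ steps in all. Tile the plane with this pattern, shifted uniformly at random. Open each edge whose ends both survive, and toss fair coins for the others. With $y=(1-2/N)^2\ge3/4$, we have $\delta\ge cy^T$.

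By the RSW Theorem, the rings of width at least $N$ independently block all open paths with probability at least some $h=h(N)\in(0,1/4)$. A proportion at most $y^i$ of the vertices are discarded at step $i+1$. Such a vertex is surrounded by $i$ earlier rings. It also lies in a discarded square of side $N^{T-i-1}$, whose boundary it reaches with average probability at most $CN^{-c(T-i-1)}\le C2^{i-T}$. Summing over $i$, and including the surviving vertices, gives
\[
 \theta(\mu)\le C\bigl(y(1-h)\bigr)^T\le C\delta^{1+\eps}
\]
for some $\eps>0$ not depending on $T$.

The best exponent in Theorem~\ref{th_lower} is therefore finite and strictly greater than $1$. We have not determined it; since Theorem~\ref{th_SS} is qualitative, our proof gives no explicit value. Nor do we know whether the theorem holds in higher dimensions with $1/2$ replaced by the critical probability. Lemmas~\ref{l_couple} and~\ref{l_entropy} make no use of planarity, but the crossing estimates depend on it throughout.

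\end{document}
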